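\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hP}{\widehat{\mathbb{P}}}
\newcommand{\hE}{\widehat{\mathbb{E}}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pinv}[1]{p^{\mathrm{inv}}_{#1,c}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Translation-invariant $1$-independent percolation\\ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random subgraph of $\Z^d$ is \emph{$k$-independent} if any two sets of edges at distance at least $k$ have independent states. Balister and Bollob\'as asked how large the edge-probability of a $1$-independent model must be, as $d\to\infty$, to force an infinite component. For arbitrary models the answer is at least $4-2\sqrt3$, by constructions whose rules vary from place to place.

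We solve the problem for translation-invariant models: their critical probability is
\[\frac{1+o(1)}{d}.\]
This corresponds to expected degree $2$, twice the critical value for independent percolation. For every fixed $k$, we show that the critical probability for translation-invariant $k$-independent models has order $1/d$. No positive association, finite energy or further symmetry is assumed. The main tool is a finite-size criterion for percolation in terms of the random walk on the random graph, which we prove using the Balog--Szemer\'edi--Gowers theorem.
\end{abstract}

{\small\textbf{Keywords:} percolation theory, locally dependent random graphs, random walks, additive combinatorics}

\section{Introduction}
\subsection{Background}

In independent bond percolation on $\Z^d$, each edge is open with probability $p$, independently of the others. Kesten~\cite{Kesten} and Gordon~\cite{Gordon} proved that the critical probability for the appearance of an infinite open component is $(1+o(1))/2d$ as $d\to\infty$. Many natural models have short-range dependencies, among them the models produced by renormalisation arguments~\cite{BBW,LSS}. One would like to know how much of this theorem survives for them.

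\begin{definition}[$k$-independence]
Let $k\geq1$. A random spanning subgraph $\G$ of $\Z^d$ is \emph{$k$-independent} if $E(\G)\cap A$ and $E(\G)\cap A'$ are independent whenever every endpoint of an edge in $A$ is at distance at least $k$ from every endpoint of an edge in $A'$. We say that $\G$ \emph{percolates} if it almost surely has an infinite component.
\end{definition}

By a zero--one law, a $k$-independent model that does not percolate almost surely has only finite components. Write $p_{k,c}(\Z^d)$ for the infimum of those $p$ for which every $k$-independent model with all edge-probabilities at least $p$ percolates. The domination theorem of Liggett, Schonmann and Stacey~\cite{LSS} gives $p_{k,c}(\Z^d)<1$ for $d\geq2$. Balister and Bollob\'as~\cite{BB} showed that $p_{1,c}(\Z^d)\geq1/2$ and posed the following problem.

\begin{problem}[Balister and Bollob\'as]\label{prob:BB}
Determine $\lim_{d\to\infty}p_{1,c}(\Z^d)$.
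\end{problem}

Day, Falgas-Ravry and Hancock~\cite{DFH} raised the lower bound to $4-2\sqrt3=0.5358\ldots$. Falgas-Ravry and Pfenninger~\cite{FP} proved that this is the limiting threshold for $\Z^2\times K_n$, and conjectured that it is also the answer to Problem~\ref{prob:BB}. Balister, Johnston, Savery and Scott~\cite{BJSS} showed that the limit is at most $0.5847$.

The construction behind the bound $4-2\sqrt3$ surrounds the origin by barriers in predetermined positions. Most models that one meets in percolation theory are instead \emph{invariant}, meaning that their law is preserved by all translations of $\Z^d$. This suggests the following quantity.

\begin{definition}
The \emph{invariant $k$-independent critical probability} $\pinv{k}(\Z^d)$ is the infimum of those $p$ for which every invariant $k$-independent model on $\Z^d$ with all edge-probabilities at least $p$ percolates.
\end{definition}

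Invariance alone forces nothing on $\Z^d$: a randomly shifted tiling by large boxes has edge-probability close to $1$ and finite components. On the $2d$-regular tree, by contrast, H\"aggstr\"om~\cite{Haggstrom} showed that an automorphism-invariant model with edge-probability at least $1/d$ has an infinite component with positive probability, and that this is sharp.

To our knowledge, the only upper bounds on $\pinv{k}(\Z^d)$ in the literature are those inherited from $p_{k,c}(\Z^d)$, which all exceed $1/2$. The closest earlier result is due to K\"ohler-Schindler and Sulser~\cite{KSS}. They proved that \emph{positively associated} $1$-independent models, invariant or not, percolate once the edge-probability exceeds $(\sqrt2+o(1))/d$. Positive association supplies a lower bound on the probability that a given path is open. In a general model with small edge-probability, even two adjacent edges may never be open together.

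\subsection{Contributions of this paper}

Our main result answers the invariant form of Problem~\ref{prob:BB}. The limit is $0$, and we determine the first-order asymptotics.

\begin{theorem}\label{thm:main}
The following hold.
\begin{enumerate}[label=\upshape(\roman*)]
\item For every $\eps>0$ and all sufficiently large $d$, every invariant $1$-independent model on $\Z^d$ with all edge-probabilities at least $(1+\eps)/d$ percolates.
\item For every $d\geq2$, we have $\pinv{1}(\Z^d)\geq \frac1d-\frac1{4d^2}$.
\end{enumerate}
In particular, $\pinv{1}(\Z^d)=(1+o(1))/d$.
\end{theorem}

Thus for $1$-independent models the lattice has asymptotically the same threshold as H\"aggstr\"om found on the tree. The order of magnitude is the same for every range of dependence.

\begin{theorem}\label{thm:k}
For every $k\geq1$ there is a constant $C_k$ such that, for all $d\geq2$,
\[\frac1d-\frac1{4d^2}\leq\pinv{k}(\Z^d)\leq\frac{C_k}{d}.\]
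\end{theorem}

Both upper bounds rest on a structure theorem. It says that an invariant model with finite components can be broken into pieces of polylogarithmic radius by deleting a vanishing proportion of its edges. The \emph{density} of an invariant random set of edges is half the expected number of its edges at the origin.

\begin{theorem}\label{thm:labels}
For every $k\geq1$ there is a constant $C'_k$ with the following property. Let $d\geq2$ and $1\leq m\leq d$, and let $\G$ be an invariant $k$-independent model on $\Z^d$ that does not percolate. Then there is a random labelling $c\colon\Z^d\to\Z^d$, jointly invariant with $\G$, such that
\begin{enumerate}[label=\upshape(\roman*)]
\item each $x$ is joined to $c(x)$ by a path in $\G$ of length at most $m$;
\item the density of edges $xy$ of $\G$ with $c(x)\neq c(y)$ is at most $C'_k(\log d)/\sqrt m$ times the density of $\G$.
\end{enumerate}
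\end{theorem}

\begin{remark}\upshape
Invariance under $2\Z^d$ would not be enough for Theorems~\ref{thm:main} and~\ref{thm:k}. Colour the edge $\{x,x+e_i\}$ according to the parity of $x_i$. Let the vertices independently pick one of the two colours uniformly, and open an edge if both its endpoints picked its colour. This model is $1$-independent with edge-probability $1/4$, and each of its components lies in a unit cube.
\end{remark}

Our results give no new bound in the unrestricted Problem~\ref{prob:BB}. For invariant models with $k\geq2$, our proof shows that $\limsup_{d\to\infty}d\cdot\pinv{k}(\Z^d)=O(k^4)$, which leaves the following open.

\begin{problem}
For $k\geq2$, does $d\cdot\pinv{k}(\Z^d)$ converge as $d\to\infty$? If so, how does the limit grow with $k$?
\end{problem}

\subsection{Organisation of the paper}

In Section~\ref{sec:criterion} we prove the finite-size criterion, Theorem~\ref{thm:criterion}. In Section~\ref{sec:proofs} we deduce Theorem~\ref{thm:labels} from it, and then prove Theorems~\ref{thm:main} and~\ref{thm:k} by counting paths and cycles of polylogarithmic length.

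\subsection{Notation}

We write $|x|$ for the $\ell^1$-norm of $x\in\Z^d$, and $a_+=\max(a,0)$. Intervals of times consist of integers, and $[s,t]$ has length $t-s$. Convolution is denoted by $*$. The edges of $\G$ are called \emph{open}, $\deg x$ is the degree of $x$ in $\G$, and $D=\E\deg0$. We assume that $D>0$. We freely use the mass-transport principle on $\Z^d$: under an invariant random rule for sending mass between vertices, the origin sends and receives the same expected mass.

Let $P$ be the transition matrix of the lazy random walk on the non-isolated vertices of $\G$. Thus $P(x,x)=1/2$, and $P(x,y)=1/(2\deg x)$ when $xy$ is open. We have
\begin{equation}\label{eq:rev}
(\deg x)P^t(x,y)=(\deg y)P^t(y,x).
\end{equation}
Under the measure $\hP$, the law of $\G$ is biased by $(\deg0)/D$. Given $\G$, the sequences $(S_t)_{t\geq0}$ and $(S_{-t})_{t\geq0}$ are independent lazy walks from $0$. By invariance and~\eqref{eq:rev}, the law of
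\begin{equation}\label{eq:shift}
\bigl(\G-S_u,\ (S_{u+t}-S_u)_{t\in\Z}\bigr)
\end{equation}
does not depend on $u$. An event \emph{holds at time $u$} if it holds for~\eqref{eq:shift}.

A \emph{trajectory} of length $T$ is a sequence $\gamma=(\gamma_0,\dots,\gamma_T)$ in $\Z^d$ with $|\gamma_{t+1}-\gamma_t|\leq1$ for all $t$. We write $\gamma[s,t]=(\gamma_s,\dots,\gamma_t)$ and put
\[W(\gamma)=(\deg\gamma_0)\prod_{t<T}P(\gamma_t,\gamma_{t+1}),\qquad w(\gamma)=\frac{\E W(\gamma)}{D}.\]
In sums, trajectories are counted up to translation. Then $w(\gamma)=\hP[S[0,T]=\gamma]$.

Two vertices are \emph{close} if their distance is at most $k+1$. Two trajectories are \emph{far apart} if no vertex of one is close to a vertex of the other. Since $W(\gamma)$ depends only on the edges meeting $\gamma$, $k$-independence gives
\begin{equation}\label{eq:indep}
\E[W(\gamma)W(\gamma')]=D^2w(\gamma)w(\gamma')\qquad\text{when $\gamma$ and $\gamma'$ are far apart.}
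\end{equation}
Finally, $B=\{x\in\Z^d:|x|\leq k+2\}$, so that $|B|\leq(2d+1)^{k+2}$.

\section{When past avoids future: a finite-size criterion}\label{sec:criterion}

We show that if the walk has a reasonable chance of being well spread out after at most $d$ steps, then it has a positive chance of escaping to infinity.

\begin{theorem}\label{thm:criterion}
For every $k\geq1$ there is a constant $C$ such that the following holds. Let $d\geq2$, let $\G$ be an invariant $k$-independent model on $\Z^d$, and put $\beta=e^{-C\log^2d}$. If
\[\hP\bigl[P^m(0,S_m)\leq\beta\bigr]\geq d^{-3}\]
for some $1\leq m\leq d$, then with positive probability the component of the origin is transient. In particular, $\G$ percolates.
\end{theorem}

The proof repeats three steps at larger and larger scales. First, if the walk is well spread out \emph{given} $\G$, then there are many times at which its past and future stay apart. Second, at such times~\eqref{eq:indep} bounds the law of the displacement by $d^{O_k(1)}$ times a convolution. In high dimensions, convolution gains much more than this factor, so the law of the walk \emph{averaged over} $\G$ is well spread out at a larger scale. Third, a comparison of two walks in the same graph converts this back into a statement given $\G$. Sections~\ref{sec:cuts} and~\ref{sec:flat} provide the tools, Section~\ref{sec:blocks} carries out the second step, and Section~\ref{sec:induction} completes the induction.

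\subsection{Diffuse intervals and cuts}\label{sec:cuts}

Put $g=2m$. A \emph{loop} of a trajectory $\gamma$ is an interval $[s,t]$ for which $\gamma_s$ and $\gamma_t$ are close. It is \emph{long} if $t-s\geq g$. Unless we say otherwise, loops are loops of $S$. An interval $[s,t]$ is \emph{$\alpha$-diffuse} if
\[P^{t-s}(S_s,S_t)\leq\alpha\deg S_t.\]
By~\eqref{eq:rev}, this condition is unchanged by reversing time.

\begin{lemma}\label{lem:diffuse}
\begin{enumerate}[label=\upshape(\roman*)]
\item Let $0\leq s\leq t\leq t'$ and $z\in\Z^d$. Given $\G$ and $(S_u)_{u\leq s}$, the probability that $[s,t]$ is $\alpha$-diffuse and $S_{t'}=z$ is at most $2d\alpha$.
\item The probability that a given interval is $\alpha$-diffuse and contained in a loop of length less than $N$ is at most $2d|B|N^2\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
The probability in (i) is at most $\sum_y\alpha(\deg y)P^{t'-t}(y,z)=\alpha\deg z$. For (ii), shift the interval to start at time $0$. Then sum (i) over the two ends of the loop and its displacement.
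\end{proof}

For a trajectory $\gamma$ of length $T\geq g$ and a family $\mathcal A$ of such trajectories, define
\[F_\gamma(x)=w(\gamma)\cdot\#\{0\leq a\leq g:\gamma_{T-a}-\gamma_0=x\},\qquad F_{\mathcal A}=\sum_{\gamma\in\mathcal A}F_\gamma.\]
Suppose that $u\in[g,T-2g]$ lies in no long loop of $\gamma$. Let $v>u$ be minimal such that $\gamma[0,u]$ and $\gamma[v,T]$ are far apart. We call these two trajectories the \emph{pieces} obtained by \emph{cutting $\gamma$ at $u$}. By minimality, $\gamma_{v-1}$ is close to $\gamma_s$ for some $s\leq u$. As $u$ lies in no long loop,
\begin{equation}\label{eq:cut}
v\leq u+g,\qquad u-g<s\leq u,\qquad\gamma_v-\gamma_s\in B.
\end{equation}

\begin{lemma}\label{lem:cut}
Let $\mathcal P$ be a set of pairs $(\gamma,u)$ as above, whose first pieces lie in $\mathcal A$ and whose second pieces lie in $\mathcal A'$. Then
\[\sum_{(\gamma,u)\in\mathcal P}F_\gamma\leq2dg\;F_{\mathcal A}*\one_B*F_{\mathcal A'}.\]
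\end{lemma}
\begin{proof}
Fix the pieces $\gamma',\gamma''$ up to translation, and fix the values of $v-u$, $u-s$ and $\gamma_v-\gamma_s$. These determine $\gamma$ except between times $u$ and $v$. The sum of $W(\gamma)$ over the missing steps is at most $W(\gamma')W(\gamma'')$. By~\eqref{eq:indep}, the sum of $w(\gamma)$ is therefore at most $Dw(\gamma')w(\gamma'')$, and $D\leq2d$. There are at most $g$ values of $v-u$, and
\[\gamma_{T-a}-\gamma_0=(\gamma_s-\gamma_0)+(\gamma_v-\gamma_s)+(\gamma_{T-a}-\gamma_v).\]
Summing over the fixed data gives the result.
\end{proof}

\subsection{A flattening lemma}\label{sec:flat}

We use three standard facts about finite non-empty subsets of an abelian group; see~\cite[Chapters 2 and 6]{TaoVu}.
\begin{itemize}
\item \emph{Balog--Szemer\'edi--Gowers theorem.} There is an absolute constant $C_0$ such that if $R\geq2$ and $\|\one_A*\one_A\|_2^2\geq|A|^3/R$, then some $A'\subseteq A$ has $|A'|\geq R^{-C_0}|A|$ and $|A'+A'|\leq R^{C_0}|A'|$.
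\item \emph{Pl\"unnecke--Ruzsa inequality.} If $|A+A|\leq R|A|$, then $|A-A-A|\leq R^3|A|$.
\item \emph{Ruzsa's triangle inequality.} $|X-Z|\,|Y|\leq|X-Y|\,|Y-Z|$.
\end{itemize}
The next lemma follows the $\ell^2$-flattening method of Bourgain and Gamburd~\cite{BG}. The idea that a subset of $\Z^d$ with small doubling meets few cosets of $2\Z^d$ appears, in entropic form, in the work of Green, Manners and Tao~\cite{GMT}.

\begin{lemma}\label{lem:flat}
There is an absolute constant $c_0>0$ such that the following holds. Let $f\colon\Z^d\to[0,1]$ have finite support and $\|f\|_1\leq1$, and let $q\geq1$ be an integer. If $f$ has mass at most $\xi$ on every coset of $2^q\Z^d$, then
\[\|f*f\|_2\leq8\xi^{c_0/q}\|f\|_2.\]
\end{lemma}
\begin{proof}
Assume $f\neq0$. Write $a=\|f\|_2^2$ and $\|f*f\|_2=8\kappa\sqrt a$, so that $\kappa\leq1/8$. Split $f=f_1+f_2+f_3$, where $f_1$ collects the values above $a/\kappa$ and $f_3$ collects those below $\kappa^2a$. Then $\|f_1\|_1\leq\kappa$ and $\|f_3\|_2\leq\kappa\sqrt a$. By Young's inequality,
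\[\|f*f-f_2*f_2\|_2\leq2\|f*(f_1+f_3)\|_2\leq4\kappa\sqrt a.\]
Hence $\|f_2*f_2\|_2\geq4\kappa\sqrt a$. The support $A$ of $f_2$ has $|A|\leq1/(\kappa^2a)$, and $f_2\leq(a/\kappa)\one_A$. Therefore
\[|A|^3\geq\|\one_A*\one_A\|_2^2\geq\kappa^6a^{-3}\geq\kappa^{12}|A|^3.\]
In particular $|A|\geq\kappa^2/a$. With $R=\kappa^{-12C_0}$, we obtain a set $A'\subseteq A$ with $|A'+A'|\leq R|A'|$ on which $f$ has mass at least $\kappa^4/R$.

Write $t\cdot A'=\{tx:x\in A'\}$. The Pl\"unnecke--Ruzsa inequality gives $|A'-2\cdot A'|\leq R^3|A'|$. Dilation is injective on $\Z^d$, so repeated use of the triangle inequality gives $|A'-2^q\cdot A'|\leq R^{3q}|A'|$. The set $A'-2^q\cdot A'$ has at least $|A'|$ elements in each coset of $2^q\Z^d$ that meets $A'$. Thus $A'$ meets at most $R^{3q}$ cosets, and
\[\xi\geq\kappa^4R^{-3q-1}\geq\kappa^{(4+48C_0)q}.\qedhere\]
\end{proof}

\subsection{Trajectories with many cuts are spread out}\label{sec:blocks}

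We now fix the parameters. Let $q$ satisfy $10m<2^q\leq20m$, and put
\[\eta=d^{-30},\quad K=\frac{20d^2|B|}{\eta},\quad\Lambda=2^{1000}K^3,\quad n_0=\Lambda^5,\quad n_{j+1}=n_j^8,\quad\alpha_j=n_j^{-30}.\]
We have $n_0\leq d^{O_k(1)}$ and $q=O(\log d)$. We can therefore choose the constant $C=C(k)$ in Theorem~\ref{thm:criterion} so that
\begin{equation}\label{eq:beta}
\beta\leq\alpha_0\qquad\text{and}\qquad8\bigl(K^2\sqrt\beta\bigr)^{c_0/q}\leq\Lambda^{-9}.
\end{equation}
Let
\[X=\bigl\{x\in\Z^d:\hP[S_t=x]\leq\sqrt\beta\ \text{ for all }0\leq t\leq5m\bigr\}.\]

We define a decreasing sequence of events $U_j$. Let $L_j$ be the event that neither $0$ nor $5m$ lies in a long loop of length at most $n_j/2$. Let $U_0$ be the event that $L_0$ holds and
\begin{equation}\label{eq:X}
S_t-S_v\in X\qquad\text{for all }v\in[0,2m]\text{ and }t\in[3m,5m].
\end{equation}
Given $U_j$, set
\[A_j=\Bigl\{\hP\bigl[U_j\bigm|S[-t,0]\bigr]<\eta\text{ for some }n_j\leq t<n_{j+1}\Bigr\},\qquad U_{j+1}=(U_j\cap L_{j+1})\setminus A_j.\]
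The event $U_j$ is determined by $S[-n_j,n_j]$. Our aim is to bound $\hP[U_j]$ away from $0$.

Discarding the events $A_j$ will let us measure the length of a trajectory by the number of times at which $U_j$ holds, and so ignore any time that the walk spends in traps. It costs little:
\begin{equation}\label{eq:alarm}
\sum_{j\geq0}\hP[U_j\cap A_j]\leq\eta.
\end{equation}
Indeed, let $\tau$ be the least $t$ that witnesses one of the events $A_j$. On $U_j\cap A_j$ we have $n_j\leq\tau<n_{j+1}$. For $t$ in this range, the event $\{\tau=t\}$ is determined by $S[-t,0]$, so $\hP[U_j,\ \tau=t]\leq\eta\,\hP[\tau=t]$. Summing over $t$ gives~\eqref{eq:alarm}.

For the rest of this subsection, fix $j$ and write $n=n_j$ and $N=n_{j+1}$. Let $\gamma$ be a trajectory of length $T$ with $w(\gamma)>0$.
\begin{itemize}
\item A time $u\in[n,T-n]$ is \emph{marked} if $U_j$ holds at time $u$ when $S[0,T]=\gamma$. Let $h(\gamma)$ be the number of marked times.
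\item We call $\gamma$ \emph{promising} if $n\leq T<N$ and $\hP\bigl[U_j\text{ holds at time }T\bigm|S[0,T]=\gamma\bigr]\geq\eta$.
\item A \emph{head} of $\gamma$ is a time $u\in[g,5m]$ that lies in no long loop of $\gamma$ and satisfies $\gamma_t-\gamma_0\in X$ for all $t\in[u-g,u]$.
\item We call $\gamma$ a \emph{block} if $T\geq2n$, it has a head, and $\gamma[s,T]$ is promising for all $0\leq s\leq T-n$.
\item A marked time $u$ is a \emph{splitting time} if neither $u$ nor $u+5m$ lies in a long loop of $\gamma$, and $\gamma[s,u]$ is promising for all $0\leq s\leq u-n$. Let $\ell(\gamma)$ be the number of splitting times.
\end{itemize}
The \emph{score} of a block is
\[\sigma=\Bigl(1-\frac{\eta h}{2\lambda}\Bigr)_+\log_2\frac{\lambda}{3n},\qquad\text{where }\lambda=\ell+3n.\]
It is large when there are many splitting times and they form a proportion at least $\eta$ of the marked times. Let $F_{H,r}$ be the sum of $F_\gamma$ over all blocks with $h\leq H$ and $\sigma\geq r$.

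\begin{lemma}\label{lem:mass}
For $H\geq n$ and every $r$,
\[\|F_{H,r}\|_1\leq KH\qquad\text{and}\qquad\|F_{H,r}*F_{H,r}\|_2\leq\Lambda^{-9}KH\|F_{H,r}\|_2.\]
\end{lemma}
\begin{proof}
Let $\mathcal A'$ be the family of promising trajectories with $h\leq H$. If $T$ is the $i$th time in $[n,\infty)$ at which $U_j$ holds, then $h(S[0,T])\geq i-n$. Hence
\[\sum_{\gamma\in\mathcal A'}w(\gamma)\leq\frac1\eta\sum_{T\geq n}\hP\bigl[U_j\text{ holds at time }T,\ h(S[0,T])\leq H\bigr]\leq\frac{H+n}{\eta}.\]
So $\|F_{\mathcal A'}\|_1\leq2(g+1)H/\eta\leq KH$, which implies the first inequality.

Now cut each block counted by $F_{H,r}$ at a head. The second pieces lie in $\mathcal A'$. Let $\mathcal A$ be the family of first pieces. By the definition of $X$, we have $F_{\mathcal A}\leq5m(g+1)\sqrt\beta\leq K\sqrt\beta$ pointwise. Moreover, $F_{\mathcal A}$ is supported on $\{|x|\leq5m\}$, which meets each coset of $2^q\Z^d$ at most once. As $2dg|B|\leq K$, Lemma~\ref{lem:cut} shows that $F_{H,r}/(KH)$ has mass at most $K^2\sqrt\beta$ on each coset. The second inequality follows from Lemma~\ref{lem:flat} and~\eqref{eq:beta}.
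\end{proof}

\begin{lemma}\label{lem:spread}
For all integers $H\geq n$ and $r$, we have $\|F_{H,r}\|_2\leq KH\Lambda^{3-r}$.
\end{lemma}
\begin{proof}
We use induction on $H$. For $r\leq3$ the bound follows from Lemma~\ref{lem:mass}, so let $r>3$. A block with score at least $r$ has $\lambda\geq24n$ and $\lambda>\eta h/2$. Consequently $h\geq\ell\geq21n$ and $\ell\geq7\lambda/8>7\eta h/16$. In particular, we may assume that $H\geq21n$. By induction, the blocks with $h\leq H/2$ contribute at most half of the required bound.

Let $\gamma$ be one of the remaining blocks, and let $u$ be its $i$th splitting time, where $\ell/3\leq i\leq2\ell/3$. There are at least $\ell/4\geq\eta H/20$ choices of $i$. Cut $\gamma$ at $u$ into $\gamma'=\gamma[0,u]$ and $\gamma''=\gamma[v,T]$. Both pieces are blocks: they have length at least $2n$, their terminal segments of length at least $n$ are promising, $\gamma'$ inherits the head of $\gamma$, and the time $u+5m$ gives a head of $\gamma''$ by~\eqref{eq:X} and~\eqref{eq:cut}.

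We use primes for the parameters of the pieces. The marked time $u$ is counted in neither piece, so $h'+h''\leq h-1$. The splitting times of $\gamma$ in $[n,u-n]$ and in $[v+n,T-n]$ remain splitting times of the respective pieces. Thus $\ell'\geq i-n$ and $\ell''\geq\ell-i-2n$. It follows that $\lambda'\geq\theta\lambda$ and $\lambda''\geq(1-\theta)\lambda$, where $\theta=(i+2n)/\lambda\in[1/3,2/3]$. Therefore
\[\theta\sigma'+(1-\theta)\sigma''\geq\Bigl(\theta-\frac{\eta h'}{2\lambda}+1-\theta-\frac{\eta h''}{2\lambda}\Bigr)\Bigl(\log_2\frac{\lambda}{3n}-2\Bigr)\geq\sigma-2\geq r-2.\]
So either one piece has score at least $r+1$, or both have score at least $r-8$.

By Lemma~\ref{lem:cut}, the sum of $F_\gamma$ over the remaining blocks is at most
\[\frac{20}{\eta H}\cdot2dg\;\one_B*\bigl(2F_{H-1,r+1}*F_{H-1,0}+F_{H-1,r-8}*F_{H-1,r-8}\bigr).\]
By Young's inequality, Lemma~\ref{lem:mass} and induction, the $\ell^2$-norm of this function is at most
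\[\frac{20K}{\eta H}(KH)^2\bigl(2\Lambda^{2-r}+\Lambda^{-9}\Lambda^{11-r}\bigr)=\frac{60K^2}{\eta\Lambda}\cdot KH\Lambda^{3-r}\leq\frac12KH\Lambda^{3-r}.\qedhere\]
\end{proof}

Let $\mathcal D$ be the family of blocks with $h\leq n^4$ and $\sigma\geq\frac12\log_2n$. Taking $H=n^4$ and $r=\lfloor\frac12\log_2n\rfloor$ in Lemma~\ref{lem:spread}, we obtain
\begin{equation}\label{eq:D}
\|F_{\mathcal D}\|_\infty\leq Kn^4\Lambda^4n^{-500}\leq n^{-495}.
\end{equation}

\subsection{From one scale to the next: proof of Theorem~\ref{thm:criterion}}\label{sec:induction}

We keep the notation $n=n_j$, $N=n_{j+1}$ and $\mathcal D$, and put $M=n^6$. Let $\mathcal E$ be the event that there are times
\[0\leq s_1\leq t_1\leq u_1<u_1'\leq s_2\leq\dots\leq s_{50}\leq t_{50}\leq u_{50}<u'_{50}\leq M-2g,\]
with $u_1\geq g$, such that for each $i$:
\begin{itemize}
\item the interval $[s_i,t_i]$ is $\alpha_j$-diffuse;
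\item neither $u_i$ nor $u_i'$ lies in a long loop of $S[0,M]$;
\item $S[v,u_i']\in\mathcal D$ for all $u_i<v\leq u_i+g$.
\end{itemize}
This event depends only on $\G$ and $S[0,M]$.

\begin{lemma}\label{lem:quenched}
The probability that $\mathcal E$ holds and $[0,M]$ is not $\alpha_{j+1}$-diffuse is at most $1/n$.
\end{lemma}
\begin{proof}
Past and future are independent given $\G$, so
\[\hE\bigl[P^M(0,S_M)\one_{\mathcal E}\bigr]=\hP[\mathcal E,\ S_{-M}=S_M].\]
We show that the right-hand side is at most $2n^{-250}$. The lemma then follows from Markov's inequality, since $\alpha_{j+1}=n^{-240}$. We distinguish two cases.

Suppose first that for every $i$ there is a time $r_i\in[u_i,u_i']$ at which the walk is close to a vertex of $S[-M,0]$. Fix all the times $s_i,t_i,r_i$, and apply Lemma~\ref{lem:diffuse}(i) for each $i$ in turn. Summing over the times, we find that this case has probability at most
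\[\bigl(M^3\cdot(M+1)|B|\cdot2d\alpha_j\bigr)^{50}\leq n^{-250}.\]

Otherwise, $S[u,u']$ and $S[-M,0]$ are far apart for some $(u,u')=(u_i,u_i')$. Let $v,s$ and $v',s'$ be the times in~\eqref{eq:cut} obtained by cutting $S[0,M]$ at $u$ and at $u'$ respectively. Put $\gamma=S[v,u']\in\mathcal D$. Since $S_M=S_{-M}$, we can concatenate $S[v',M]$ and $S[-M,u]$ into a single trajectory $\zeta$. By construction, $\gamma$ and $\zeta$ are far apart.

Fix the times $u,v,s,u',v'$ and the vectors $S_v-S_s$ and $S_{v'}-S_{s'}$ in $B$. For given $\gamma$ and $\zeta$, the sum of $W(S[-M,M])$ over the steps in $[u,v]$ and $[u',v']$ is at most $2dW(\gamma)W(\zeta)$. By~\eqref{eq:indep}, the corresponding probability is at most $4d^2w(\gamma)w(\zeta)$. The fixed data and $\zeta$ determine $S_{s'}-S_v$, and $s'$ is one of the last $g+1$ times of $\gamma$. So for each $\zeta$, the sum of $w(\gamma)$ over the admissible $\gamma$ is at most $\|F_{\mathcal D}\|_\infty$. The length of $\zeta$ is fixed, so the sum of $w(\zeta)$ is at most $1$. By~\eqref{eq:D}, this case has probability at most $4d^2|B|^2M^5n^{-495}\leq n^{-250}$.
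\end{proof}

Let $\Gamma_j$ be the event that $U_j$ holds and each of $[-n_j/4,0]$ and $[5m,n_j/4]$ contains an $\alpha_j$-diffuse interval.

\begin{lemma}\label{lem:step}
For every $j\geq0$,
\[\hP[\Gamma_{j+1}]\geq\hP[\Gamma_j]-\hP[U_j\cap A_j]-2\eta\,\hP[U_j\setminus U_{j+1}]-\frac3{n_j}.\]
\end{lemma}
\begin{proof}
A loop of length greater than $n/2$ that contains $0$ or $5m$ must contain $[-n/4,0]$ or $[5m,n/4]$. These have at most $n^2$ subintervals between them, and $2d|B|n^2N^2\alpha_j\leq1/n$. Lemma~\ref{lem:diffuse}(ii) therefore gives
\begin{equation}\label{eq:step1}
\hP[\Gamma_j\cap U_{j+1}]\geq\hP[\Gamma_j]-\hP[U_j\cap A_j]-\frac1n.
\end{equation}

Let $Y$ be the set of times in $[0,N/4)$ at which $\Gamma_j\cap U_{j+1}$ holds. We show that $\Gamma_{j+1}$ holds at most of them. Partition $[0,N/4)$ into \emph{groups} of $M$ consecutive times, and each group into \emph{cells} of $n^4$ consecutive times. For a cell, let $a$ and $a'$ be the numbers of its times at which $U_j$ and $U_{j+1}$ hold. The cell is \emph{rich} if $a'\geq\max(3n^2,\eta a)$ and it contains an $\alpha_j$-diffuse interval. A group is \emph{useful} if it has at least $101$ rich cells. The group starting at $t$ is \emph{diffuse} if $[t,t+M]$ is $\alpha_{j+1}$-diffuse.

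We claim that $\mathcal E$ holds at the starting time of every useful group. Consider a rich cell, and let $u$ and $u'$ be its first and last times at which $U_{j+1}$ holds. Neither lies in a long loop of length at most $M$. Let $u<v\leq u+g$. The trajectory $S[v,u']$ has a head, because $U_{j+1}$ holds at $u$. Its terminal segments of length at least $n$ are promising, because $A_j$ fails at $u'$. So it is a block. Every time in $[v+n,u'-n]$ at which $U_{j+1}$ holds is a splitting time of this block. Hence $\lambda\geq a'\geq\max(3n^2,\eta h)$, and $S[v,u']\in\mathcal D$. Using the first $100$ rich cells alternately for diffuse intervals and for blocks proves the claim.

We now discard the following times from $Y$.
\begin{itemize}
\item Times in cells that are not rich. Such a cell contains at most $3n^2+2\eta(a-a')$ times of $Y$. Indeed, $a'<\eta a$ implies $a'\leq2\eta(a-a')$, and a cell without an $\alpha_j$-diffuse interval meets $Y$ only within distance $n/4$ of its ends.
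\item Times in rich cells of groups that are not useful. There are at most $100n^4$ per group.
\item Times in groups that are useful but not diffuse. By the claim and Lemma~\ref{lem:quenched}, each group has probability at most $1/n$ of being of this kind.
\item Times in the first diffuse group and in the last two diffuse groups.
\end{itemize}
At every remaining time, $\Gamma_{j+1}$ holds. Taking expectations and dividing by $N/4$, we get
\[\hP[\Gamma_{j+1}]\geq\hP[\Gamma_j\cap U_{j+1}]-2\eta\,\hP[U_j\setminus U_{j+1}]-\frac1n-\frac{115}{n^2}.\]
Together with~\eqref{eq:step1}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $\pi_i$ be the probability that $i$ consecutive intervals of length $m$, placed end to end, are all $\beta$-diffuse. By assumption, $\pi_1\geq d^{-3}$. Past and future are independent and identically distributed given $\G$, so the Cauchy--Schwarz inequality gives $\pi_{2i}\geq\pi_i^2$. Thus with probability at least $d^{-24}$, the intervals $[im,(i+1)m]$ with $-1\leq i\leq6$ are all $\beta$-diffuse.

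A long loop containing $0$ or $5m$ contains one of these intervals. By Lemma~\ref{lem:diffuse}(ii), the probability that they are all $\beta$-diffuse and $L_0$ fails is at most $1/n_0$. The complement of $X$ has at most $(5m+1)/\sqrt\beta$ elements. By Lemma~\ref{lem:diffuse}(i), the probability that $[2m,3m]$ is $\beta$-diffuse and~\eqref{eq:X} fails is at most $2d(2m+1)^2(5m+1)\sqrt\beta\leq1/n_0$. As $\beta\leq\alpha_0$, it follows that $\hP[\Gamma_0]\geq d^{-24}-2/n_0$.

The events $U_j\setminus U_{j+1}$ are disjoint. Lemma~\ref{lem:step} and~\eqref{eq:alarm} therefore show that, for every $j$,
\[\hP[U_j]\geq\hP[\Gamma_j]\geq d^{-24}-3\eta-\frac8{n_0}\geq\frac12d^{-24}.\]
So $\bigcap_jU_j$ has positive probability. On this event time $0$ lies in no long loop, so the walk does not visit the origin after time $g$. Hence the component of the origin is transient with positive probability.
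\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:k} and~\ref{thm:labels}}\label{sec:proofs}

\subsection{Breaking up finite components: proof of Theorem~\ref{thm:labels}}

We use the entropy method of Kaimanovich and Vershik~\cite{KV}, in a quantitative form similar to that in~\cite{BDKY}, followed by correlated sampling in the style of Kleinberg and Tardos~\cite{KT}.

Let $\mathcal H_t=\hE[-\log P^t(0,S_t)]$. Since $\G$ does not percolate and $P^m(0,S_m)\geq(4d)^{-m}$, Theorem~\ref{thm:criterion} gives
\[\mathcal H_m\leq C\log^2d+d^{-3}m\log(4d)=O_k(\log^2d).\]
Choose $t<m$ with $\mathcal H_{t+1}-\mathcal H_t\leq\mathcal H_m/m$. Put $\nu_x=P^t(x,\cdot)$ and $\nu=P^{t+1}(0,\cdot)$. By stationarity,
\[\mathcal H_{t+1}-\mathcal H_t=\hE\log\frac{\nu_{S_1}(S_{t+1})}{\nu(S_{t+1})},\]
which is the expected relative entropy of $\nu_{S_1}$ with respect to $\nu$. Let $y$ be a uniformly random neighbour of $0$ in $\G$. The first step of the walk stays at $0$ or moves to such a neighbour with equal probability. So the triangle inequality and Pinsker's inequality give
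\begin{equation}\label{eq:TV}
\hE\|\nu_0-\nu_y\|_{\mathrm{TV}}\leq2\,\hE\|\nu_{S_1}-\nu\|_{\mathrm{TV}}\leq\sqrt{2\mathcal H_m/m}.
\end{equation}

Take independent exponential variables $(\xi_z)_{z\in\Z^d}$ of mean $1$. For a non-isolated vertex $x$, let $c(x)$ be the vertex $z$ minimising $\xi_z/\nu_x(z)$. For isolated $x$, let $c(x)=x$. Then (i) holds. Given $\G$, the probability that $c(x)=c(y)=z$, for $z$ in the support of both $\nu_x$ and $\nu_y$, is
\[\Bigl(\sum_{z'}\max\Bigl\{\frac{\nu_x(z')}{\nu_x(z)},\frac{\nu_y(z')}{\nu_y(z)}\Bigr\}\Bigr)^{-1}\geq\frac{\min\{\nu_x(z),\nu_y(z)\}}{1+\|\nu_x-\nu_y\|_{\mathrm{TV}}}.\]
Summing over $z$, we see that $c(x)\neq c(y)$ with conditional probability at most $2\|\nu_x-\nu_y\|_{\mathrm{TV}}$. The ratio of the two densities in (ii) is $\hP[c(0)\neq c(y)]$, with $y$ a uniformly random neighbour of $0$. So (ii) follows from~\eqref{eq:TV}.\qed

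\subsection{Lower bound construction: proof of Theorem~\ref{thm:main}(ii)}

Let each vertex independently choose one of its $2d$ edges uniformly at random, and open all chosen edges. This is the undirected $1$-neighbour graph of Jahnel, K\"oppl, Lodewijks and T\'obi\'as~\cite{JKLT}. It is invariant and $1$-independent, with edge-probability $\frac1d-\frac1{4d^2}$. It is known not to percolate, and we recall the short argument.

If a self-avoiding path with $n$ edges is open, then it has a vertex $x$ such that all its other vertices chose their edge of the path leading towards $x$. So the expected number of such paths from the origin is at most $2d(2d-1)^{n-1}(n+1)(2d)^{-n}$, which tends to $0$. This also proves the lower bound in Theorem~\ref{thm:k}.\qed

\subsection{Upper bound: proof of Theorem~\ref{thm:main}(i)}

Fix $0<\eps<1$ and put $p=(1+\eps)/d$. Suppose that for arbitrarily large $d$ there is a counterexample $\G$. By deleting edges independently, we may assume that all edge-probabilities equal $p$, so that $\G$ has density $1+\eps$. We shall show that, after the removal of a few edges, very few edges lie on short cycles. Theorem~\ref{thm:labels} will then force the density to be at most $1+o(1)$.

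Set $m=\lceil\log^3d\rceil$ and $\Delta=\lceil\log^6d\rceil$. A \emph{hub} is a vertex of degree greater than $\Delta$ in $\G$. A given vertex is a hub with probability at most $4/\Delta$.

\begin{lemma}\label{lem:hubs}
The edges lying on an open path of length $1$ or $2$ between distinct hubs have density $o(1)$.
\end{lemma}
\begin{proof}
Take the labelling $c$ from Theorem~\ref{thm:labels}. Consider the pairs $(y,x)$ in which $y$ is a hub and $yx$ is open. Call such a pair \emph{regular} if $c(x)=c(y)$ and $|x-c(y)|>|y-c(y)|$. At most $m$ lattice neighbours of $y$ are nearer to $c(y)$ than $y$ is. So the expected number of irregular pairs per vertex is at most $4m/\Delta+o(1)=o(1)$. Every open edge between hubs gives an irregular pair.

It remains to count the regular pairs $(y,x)$ for which $x$ is joined to a second hub. If $(y,x)$ is the only regular pair ending at $x$, we charge it to an irregular pair ending at $x$. Each irregular pair is charged at most once.

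Otherwise there is a regular pair $(y',x)$ with $y'\neq y$. Let $z$ be the common label, and write $x=y+e=y'+e'$. Both $e$ and $e'$ have positive inner product with $x-z$. So they are orthogonal, and $\langle y-z,e'\rangle>0$. This leaves at most $m$ choices of $e'$ for each hub $y$. For fixed $y$ and $e'$, the edges $\{y+e,y+e-e'\}$ with $e\perp e'$ form a matching, so their states are independent. The probability that more than $\log^2d$ of them are open is $d^{-\omega(1)}$. Hence the expected number of such pairs $(y,x)$ per vertex is at most $4m(\log^2d)/\Delta+o(1)=o(1)$.
\end{proof}

Let $\G'$ be obtained from $\G$ by deleting the edges in Lemma~\ref{lem:hubs}. Then $\G'$ is invariant and $5$-independent, has density $1+\eps-o(1)$, and does not percolate. Any two hubs are at distance at least $3$ in $\G'$. Degrees and the word `open' continue to refer to $\G$.

Call a pair $(e,e')$ of distinct unit vectors of $\Z^d$ \emph{heavy} if
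\[\Pb\bigl[\{0,e\}\text{ and }\{0,e'\}\text{ are open, and }\deg0\leq3\Delta\bigr]>d^{-7/4}.\]
These probabilities sum to at most $9\Delta^2$, so there are at most $9\Delta^2d^{7/4}$ heavy pairs.

\begin{lemma}\label{lem:cycles}
The expected number of cycles of $\G'$ through the origin with length between $6$ and $2m$ is $o(1)$.
\end{lemma}
\begin{proof}
Let $x_0=0,x_1,\dots,x_{2\ell-1}$ be such a cycle, with indices taken modulo $2\ell$. A \emph{segment} consists of six vertices $x_i,\dots,x_{i+5}$, with $i$ even, whose two \emph{centres} $x_{i+1}$ and $x_{i+4}$ are not hubs. Since hubs are at distance at least $3$, one of the pairs $(x_1,x_4)$, $(x_3,x_6)$, $(x_5,x_8)$ contains no hub. Applying this observation to successive runs of ten vertices, we find $t=\max(1,\lfloor\ell/5\rfloor)\geq\ell/9$ disjoint segments. The other vertices of the cycle are covered by $\ell-3t$ disjoint edges of the cycle.

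Fix a lattice cycle and the positions of the segments. Call a centre \emph{heavy} if its two cycle edges form a heavy pair, and let $t'$ be the number of segments with a heavy centre. In each of these segments, we require only that three disjoint edges are open. In each other segment, we require for both centres $x$ that the two cycle edges at $x$ are open and that $x$ has at most $\Delta$ open edges in coordinates not used by the cycle. This event implies $\deg x\leq\Delta+2\ell\leq3\Delta$, so it has probability at most $d^{-7/4}$. All these events, together with those for the remaining $\ell-3t$ edges, depend on pairwise vertex-disjoint sets of edges. As $d^{-7/2}\leq p^3d^{-1/2}$, the cycle occurs with these segments with probability at most
\begin{equation}\label{eq:cycleprob}
p^\ell d^{-(t-t')/2}.
\end{equation}

The \emph{pattern} of a cycle records the positions of the segments, which centres are heavy, the signs of the steps, and which steps use the same coordinate. There are $\ell^{O(\ell)}$ patterns. Fix one, with $\ell-a$ distinct coordinates. Each coordinate is used an even number of times. So $a\geq0$, and at most $4a$ steps lie in coordinates used more than twice. Thus at least $t'-4a$ heavy centres involve two distinct coordinates, each used exactly twice. Each such centre shares a coordinate with at most two others. We can therefore select $b\geq(t'-4a)_+/3$ of them with pairwise disjoint pairs of coordinates. It follows that the number of cycles with this pattern is at most
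\[d^{\ell-a}\bigl(9\Delta^2d^{-1/4}\bigr)^b.\]
Now $a+b/4+(t-t')/2\geq t/12\geq\ell/108$. Multiplying by~\eqref{eq:cycleprob} and summing over patterns, we find that the expected number of cycles of length $2\ell$ is at most $(\log d)^{O(\ell)}d^{-\ell/108}$. The sum over $3\leq\ell\leq m$ is $o(1)$.
\end{proof}

This count does not exclude $4$-cycles. We show instead that if these were common, then by $1$-independence so would be pairs of $4$-cycles sharing an edge, and such pairs can be excluded by counting.

\begin{lemma}\label{lem:squares}
The edges lying on a $4$-cycle of $\G'$ have density $o(1)$.
\end{lemma}
\begin{proof}
A $4$-cycle of $\G'$ contains at most one hub. It therefore suffices to show, for each lattice edge $xy$, that the expected number of open $4$-cycles through $xy$, on the event that neither $x$ nor $y$ is a hub, is $o(1/d)$.

Split the $2d-2$ unit vectors orthogonal to $y-x$ uniformly at random into two sets $J$ and $J'$, independently of $\G$. For $e\in J$, let $Y_e$ indicate that $\{x+e,y+e\}$ is open. Let $Z_e$ indicate that the cycle $x,y,y+e,x+e$ is open and that each of $x,y$ has at most $\Delta$ open edges with direction in $J'$. Put $Y=\sum_{e\in J}Y_e$ and $Z=\sum_{e\in J}Z_e$. The expectation we must bound is at most $2\E Z$.

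We first show that
\begin{equation}\label{eq:books}
\E[Z(Z-1)]=o(1/d).
\end{equation}
By Chernoff's bound, the probability that $Z>0$ while $x$ or $y$ has degree greater than $3\Delta$ is $e^{-\Omega(\Delta)}=d^{-\omega(1)}$. Now fix $e\neq e'$, and consider the event that both corresponding cycles are open and $\deg x,\deg y\leq3\Delta$. It requires three disjoint edges to be open, so it has probability at most $p^3$. It also requires, at each of $x$ and $y$, that the edges in directions $e,e'$ are open and that at most $3\Delta-1$ edges other than $xy$ are open. The requirements at $x$ and at $y$ concern vertex-disjoint sets of edges. So if $(e,e')$ is not heavy, the probability is at most $d^{-7/2}$. Hence
\[\E[Z(Z-1)]\leq9\Delta^2d^{7/4}p^3+4d^2\cdot d^{-7/2}+d^{-\omega(1)},\]
which gives~\eqref{eq:books}.

Fix an integer $r\geq1$, and condition on a choice of $J$ with $|J|\geq d/2$. The other choices have total probability $e^{-\Omega(d)}$. Let $\pi$ be the probability that a binomial variable with parameters $|J|-1$ and $p$ equals $r$. For large $d$, this is bounded below by a positive constant depending only on $r$. The $Y_e$ are independent of each other and of the state of $xy$. Moreover, $Z_e\leq Y_e$, and $Z_e$ is independent of $(Y_{e'})_{e'\in J\setminus\{e\}}$. Consequently
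\[\E\bigl[Z\one_{Y=r+1}\bigm|J\bigr]=\pi\,\E[Z\mid J],\qquad\Pb[xy\text{ open},\ Y=r+1\mid J]=p\cdot\frac{|J|p}{r+1}\,\pi\leq\frac{4p\pi}{r+1}.\]
Multiply the inequality $Z\leq\one_{xy\text{ open}}+Z(Z-1)$ by $\one_{Y=r+1}$, take conditional expectations and divide by $\pi$. Averaging over $J$ and using~\eqref{eq:books}, we obtain $\E Z\leq4p/(r+1)+o(1/d)$. As $r$ was arbitrary, $\E Z=o(1/d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Apply Theorem~\ref{thm:labels} to $\G'$, with $k=5$ and the same $m$. The edges of $\G'$ whose endpoints have different labels have density $o(1)$. If both endpoints of an edge have label $z$, assign the edge to the endpoint that is further from $z$ in $\G'$. The two distances differ because $\Z^d$ is bipartite.

Suppose that two edges $xy$ and $xy'$ are assigned to $x$. Shortest paths in $\G'$ from $y$ and $y'$ to $c(x)$ avoid $x$ and have length at most $m-1$. So both edges lie on a cycle of $\G'$ of length at most $2m$. By Lemmas~\ref{lem:cycles} and~\ref{lem:squares}, such edges have density $o(1)$. Apart from them, at most one edge is assigned to each vertex. Hence $\G'$ has density at most $1+o(1)$, a contradiction.
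\end{proof}

\subsection{Longer range: proof of Theorem~\ref{thm:k}}

It remains to prove the upper bound. Fix $k$, and put
\[n=(k+1)(2k+8),\qquad b=n+k+2,\qquad L=3b^2,\qquad D=32L.\]
We show that for large $d$, every invariant $k$-independent model $\G$ with all edge-probabilities equal to $p=D/2d$ percolates. Larger edge-probabilities are handled by independent deletion, and the finitely many remaining $d$ by increasing $C_k$.

Let $m=\lceil\log^3d\rceil$ and $T_0=3bm$. A trajectory that moves at every step is \emph{straight} if any two steps fewer than $L$ apart use different coordinates. A straight trajectory is \emph{separated} if none of its proper sub-trajectories of length at least $k+2$ has close endpoints.

We need Bonami's inequality~\cite{Bonami}: if $\varphi=\sum_{|A|=n}f(A)\prod_{i\in A}\chi_i$, where the $\chi_i$ are independent uniform signs, then $(\E|\varphi|^t)^{1/t}\leq(t-1)^{n/2}\|f\|_2$ for all $t\geq2$.

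\begin{lemma}\label{lem:straight}
Let $d$ be large, $2b\leq T\leq T_0$ and $x\in\Z^d$. The sum of $\E W(\gamma)$ over the separated trajectories of length $T$ from $0$ to $x$ is at most $(2d)^bd^{-\lfloor T/b\rfloor}$.
\end{lemma}
\begin{proof}
For a set $A$ of $n$ coordinates, let $f(A)$ be the sum of $w$ over the straight trajectories of length $n$ that use these coordinates. Such a trajectory is a lattice geodesic, so it contains $2k+8$ edges at pairwise distance at least $k$. Its weight $W$ is at most $1$, and vanishes unless these edges are open. So $\|f\|_\infty=O_k(d^{-2k-8})$. As $\|f\|_1\leq1$, we get $\|f\|_2=O_k(d^{-k-4})$.

Regard $f$ as a function on $(\Z/2\Z)^d$, and put $t=\lfloor T/b\rfloor$. By Fourier inversion and Bonami's inequality, the $t$-fold convolution of $f$ is everywhere at most $\E|\varphi|^t\leq(t^{n/2}\|f\|_2)^t$.

Divide $\gamma$ into $t$ pieces of $n$ steps, each followed by $k+2$ further steps, and a remainder of fewer than $b$ steps. The pieces are pairwise far apart, and $W(\gamma)$ is at most the product of their weights $W$. So $\E W(\gamma)$ is at most $D^t$ times the product of their weights $w$. Once the steps outside the pieces are chosen, the sum of the displacements of the pieces is prescribed. The total is therefore at most
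\[(2d)^b\bigl(D(2d)^{k+2}t^{n/2}\|f\|_2\bigr)^t.\]
Since $t\leq3m$, the expression in brackets is $d^{-2+o(1)}\leq d^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k}]
Call a separated trajectory of length $T$ \emph{forbidden} if either $k+2\leq T\leq T_0$ and its endpoints are close, or $T=T_0$ and its endpoints are at distance at most $2m$. In the first case $T>L$, because straight trajectories of length at most $L$ are geodesics. Let $\Phi(x)$ be the sum of $32^TW(\gamma)$ over the forbidden trajectories $\gamma$ starting at $x$, where $T$ is the length of $\gamma$. By Lemma~\ref{lem:straight},
\[\E\Phi(0)\leq(2d)^b\Bigl(|B|\sum_{T>3b^2}32^Td^{-\lfloor T/b\rfloor}+(2d+1)^{2m}32^{3bm}d^{-3m}\Bigr)=O_k(1/d).\]
Call $x$ \emph{bad} if $T_0\Phi(x)\geq\deg x$. The open edges meeting a bad vertex have density at most $T_0\,\E\Phi(0)=o(1)$.

Suppose that $\G$ does not percolate, and take the labelling from Theorem~\ref{thm:labels}. Delete all edges that meet a bad vertex or join vertices with different labels. The remaining density is $D/2-o(1)$. In each of the finite components that remain, repeatedly delete any vertex $x$ with fewer than $\max(\deg x,D)/8$ remaining edges, where $\deg x$ is still the degree in $\G$. The resulting graph $\mathbf H$ does not depend on the order of the deletions, so it is invariant. This last step removes edges of density at most $\E[\deg0+D]/8=D/4$. So with positive probability $\mathbf H$ is non-empty. Fix such an outcome.

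Start at a vertex of $\mathbf H$ and take $T_0$ steps. At each step, choose uniformly among the edges of $\mathbf H$ at the current vertex whose coordinate was not used in the previous $L-1$ steps. Degrees in $\mathbf H$ are at least $D/8=4L$, so at least half of the edges are allowed. Each step from a vertex $x$ therefore has probability at most $16/\deg x$. Consequently, given that the walk is at $x$ at some time, the probability that a forbidden sub-trajectory starts at that time is at most $\Phi(x)/\deg x<1/T_0$. So with positive probability the walk has no forbidden sub-trajectory.

However, the walk is straight, and it ends within distance $2m$ of its start because all its vertices have the same label. If it has a sub-trajectory of length at least $k+2$ with close endpoints, then a shortest one is forbidden. If it has none, then the whole walk is forbidden. This contradiction shows that $\G$ percolates.
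\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} P.~Balister and B.~Bollob\'as.
Critical probabilities of 1-independent percolation models.
\emph{Combinatorics, Probability and Computing}, 21:11--22, 2012.

\bibitem{BBW} P.~Balister, B.~Bollob\'as and M.~Walters.
Continuum percolation with steps in the square or the disc.
\emph{Random Structures \& Algorithms}, 26:392--403, 2005.

\bibitem{BJSS} P.~Balister, T.~Johnston, M.~Savery and A.~Scott.
Improved bounds for 1-independent percolation on $\Z^n$.
arXiv:2206.12335, 2022.

\bibitem{BDKY} I.~Benjamini, H.~Duminil-Copin, G.~Kozma and A.~Yadin.
Disorder, entropy and harmonic functions.
\emph{The Annals of Probability}, 43:2332--2373, 2015.

\bibitem{Bonami} A.~Bonami.
\'Etude des coefficients de Fourier des fonctions de $L^p(G)$.
\emph{Annales de l'Institut Fourier}, 20:335--402, 1970.

\bibitem{BG} J.~Bourgain and A.~Gamburd.
Uniform expansion bounds for Cayley graphs of $SL_2(\mathbb{F}_p)$.
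\emph{Annals of Mathematics}, 167:625--642, 2008.

\bibitem{DFH} A.~N.~Day, V.~Falgas-Ravry and R.~Hancock.
Long paths and connectivity in 1-independent random graphs.
\emph{Random Structures \& Algorithms}, 57:1007--1049, 2020.

\bibitem{FP} V.~Falgas-Ravry and V.~Pfenninger.
1-independent percolation on $\Z^2\times K_n$.
\emph{Random Structures \& Algorithms}, 62:887--910, 2023.

\bibitem{Gordon} D.~M.~Gordon.
Percolation in high dimensions.
\emph{Journal of the London Mathematical Society}, 44:373--384, 1991.

\bibitem{GMT} B.~Green, F.~Manners and T.~Tao.
Sumsets and entropy revisited.
arXiv:2306.13403, 2023.

\bibitem{Haggstrom} O.~H\"aggstr\"om.
Infinite clusters in dependent automorphism invariant percolation on trees.
\emph{The Annals of Probability}, 25:1423--1436, 1997.

\bibitem{JKLT} B.~Jahnel, J.~K\"oppl, B.~Lodewijks and A.~T\'obi\'as.
Percolation in lattice $k$-neighbor graphs.
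arXiv:2306.14888, 2023.

\bibitem{KV} V.~A.~Kaimanovich and A.~M.~Vershik.
Random walks on discrete groups: boundary and entropy.
\emph{The Annals of Probability}, 11:457--490, 1983.

\bibitem{Kesten} H.~Kesten.
Asymptotics in high dimensions for percolation.
In \emph{Disorder in Physical Systems}, pages 219--240. Oxford University Press, 1990.

\bibitem{KT} J.~Kleinberg and \'E.~Tardos.
Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields.
\emph{Journal of the ACM}, 49:616--639, 2002.

\bibitem{KSS} L.~K\"ohler-Schindler and A.~L.~Sulser.
Critical probabilities for positively associated, finite-range dependent percolation models.
arXiv:2405.07345, 2024.

\bibitem{LSS} T.~M.~Liggett, R.~H.~Schonmann and A.~M.~Stacey.
Domination by product measures.
\emph{The Annals of Probability}, 25:71--95, 1997.

\bibitem{TaoVu} T.~Tao and V.~H.~Vu.
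\emph{Additive Combinatorics}.
Cambridge University Press, 2006.

\end{thebibliography}
\end{document}
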